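\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\bd}{\boldsymbol d}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\sP}{\mathsf P}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
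\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fM}{\mathfrak M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\nd}{end}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Comp}{Comp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\re}{Re}
\newcommand{\Els}{\Ext^1_{\mathrm{ls}}}

\begin{document}

\title[Generic extensions and parabolic induction]
{Generic extensions and parabolic induction for arbitrary components
of Lusztig's nilpotent varieties in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

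\begin{abstract}
The irreducible components $C$ of the nilpotent varieties of type $A$ parametrize irreducible
representations $\bpi(C)$ of general linear groups over a non-archimedean local field. We prove that
\[
 \bpi(C*D)\hookrightarrow\bpi(C)\times\bpi(D)
\]
for all components $C$ and $D$, where $*$ is the generic extension of Aizenbud and Lapid.
This was conjectured by Lapid and M\'inguez, and was known when one of the two components is rigid.
The proof rests on a saturation theorem for complexes over a graded polynomial ring in three
variables, which we deduce from an unobstructedness property of bricks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q$ be the quiver with vertices $\Z$ and arrows $i\to i+1$, and let $\Pi$ be its preprojective
algebra over $\C$. The $\Pi$-modules of a given dimension vector form Lusztig's nilpotent variety.
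Write $\Comp$ for the set of irreducible components of all these varieties. Aizenbud and Lapid \cite{AL}
showed that the extensions of a general $x\in C$ by a general $y\in D$ are dense in a third
component, denoted $C*D$.

Now let $F$ be a non-archimedean local field, and fix a supercuspidal representation $\varrho$ of some
$\GL_\ell(F)$. Multisegments $\m$ index both the components $\mathbf C_\m$ and the irreducible smooth
complex representations $Z(\m)$ supported on the cuspidal line of $\varrho$ \cite{Zel}.
Put $\bpi(\mathbf C_\m)=Z(\m)$, and denote normalized parabolic induction by $\times$.
Building on work of Geiss and Schr\"oer \cite{GS}, Lapid and M\'inguez conjectured
\cite[Conjecture 5.1]{LM25} that
\begin{equation}\label{eq:LM}
 \bpi(C*D)\hookrightarrow\bpi(C)\times\bpi(D)\qquad\text{for all }C,D\in\Comp .
\end{equation}
Recall that $\pi$ is $\square$-irreducible if $\pi\times\pi$ is irreducible. When one of the factors has this
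property, the product has irreducible socle \cite[Theorem 4.1.B]{LM25}, and \eqref{eq:LM} is the formula
\begin{equation}\label{eq:soc}
 \bpi(C*D)=\soc\bigl(\bpi(C)\times\bpi(D)\bigr).
\end{equation}

Work on the conjecture has centred on rigid components, namely those with an open orbit.
It was proved in \cite{LM25} when one component is rigid and regular, and in
\cite[Theorem 1.1]{LM26} when one component is rigid and multiplicity free. Droschl \cite[Theorem 1]{Dro}
then proved it whenever one component is rigid. We remove the rigidity assumption.

\begin{theorem}\label{thm:main}
For all $C,D\in\Comp$, the representation $\bpi(C*D)$ embeds in $\bpi(C)\times\bpi(D)$.
In particular, \eqref{eq:soc} holds whenever the socle is irreducible, for instance
if $\bpi(C)$ or $\bpi(D)$ is $\square$-irreducible.
\end{theorem}

The socle formula therefore no longer depends on the conjecture that $\square$-irreducibility implies
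rigidity, which is proved in \cite{LM26} for multiplicity free components. We do not address that conjecture here.

We outline the argument. The composition factors of $\bpi(C)\times\bpi(D)$ carry degrees, computed by hyperbolic
restriction, and those of top degree lie in the socle. As in \cite{Dro}, vanishing cycles bound these degrees
by the dimension $h$ of a space of extensions. One has to show that $\bpi(C*D)$ occurs in degree $h$.
The proofs in \cite{LM26,Dro} pass to high powers of a rigid component and then cancel them, and this is not
available in general. Instead, we produce the required class from an algebraic cycle.

The component $C*D$ is governed by the image $I$ of a general map between two modules over
a graded polynomial ring $\C[u,v,w]$. Such modules are the critical points of $\tr(w[u,v])$. We look for a
subvariety of the zero locus of this function whose tangent space is maximal isotropic for the Hessian.
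The basic observation is that $uvw$ has degree zero and so kills every brick. This makes certain
deformations of a brick unobstructed (Lemma~\ref{lem:brick}). From it we deduce that the rank of the general map is
homogeneous under passage to multiples (Corollary~\ref{cor:rho}). For a suitable multiple, the image
has a canonical filtration with rigid layers (Proposition~\ref{prop:layers}), and the
subvariety can be built layer by layer (Theorem~\ref{thm:null}). Torus localization brings us back from the
multiple to the original pair.

Several ideas come from elsewhere. Section~\ref{sec:sat} is in the spirit of Schofield's theory of general
representations \cite{Sch} and of the saturation problem for general presentations \cite{DF,Fei}.
Its first application of towers is a homological form of the Wong sequences of \cite{IKQS}.
The filtration in Section~\ref{sec:null} is modelled on the broken lines of \cite{GHKK,CMMM}.
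The half-space arguments in Section~\ref{sec:proof} are instances of dimensional reduction \cite[Appendix A]{Dav}.

Section~\ref{sec:prelim} sets up the notation and the translation of the problem.
Sections~\ref{sec:sat} and~\ref{sec:null} contain the algebra and the geometry, and
Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Conventions}
The ground field is $\C$. The symbols $\hom$, $\ext$ and $\nd$ stand for the dimensions of $\Hom$, $\Ext$ and $\End$.
A \emph{brick} is an object with $\End=\C$. A \emph{very general} point is one that is generic over a countable
field of definition of the data chosen before it. We write $\mathbf M(\m)$ for the $Q$-module with multisegment $\m$,
and define $\m*\n$ by $\mathbf C_{\m*\n}=\mathbf C_\m*\mathbf C_\n$. In the extensions defining it, the
submodule lies in $\mathbf C_\n$.

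\subsection{Modules and complexes}
Grade $\C[u,v,w]$ by $\Z^2$, with $\deg u=(1,0)$, $\deg v=(0,1)$ and $\deg w=(-1,-1)$. Put
\[
 t=uvw,\qquad R=\C[u,v,w]\otimes_{\C[t]}\C[[t]].
\]
Unless qualified by $Q$ or $\Pi$, a \emph{module} is a finite-dimensional graded $R$-module. It is thus a
representation, with commutativity relations, of the quiver with vertex set $\Z^2$ and three arrows $u,v,w$
leaving each vertex. The arrows are the edges of a triangulation of the plane, whose faces are oriented $3$-cycles.

For a dimension vector $\bd$, let $E_{\bd}$ be the space of all triples $(u,v,w)$, without relations, and $G_{\bd}$
the base change group. The scheme $\Rep_{\bd}$ of modules is the critical locus of
$\Phi=\tr(w[u,v])$ on $E_{\bd}$. Its tangent space at $M$ has dimension $\dim G_{\bd}+\delta(M)$, where
\[
 \delta(M)=\ext^1(M,M)-\nd M .
\]

A \emph{complex} is a bounded complex of finitely generated graded free $R$-modules, up to homotopy.
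We identify a module with its free resolution. Since $\deg t=0$, local duality reads
\begin{equation}\label{eq:CY}
 \Ext^j(\sX,A)\simeq\Ext^{3-j}(A,\sX)^*
\end{equation}
for a complex $\sX$ and a module $A$. We use this constantly. The Euler form
$\chi(A,\sX)=\sum(-1)^j\ext^j(A,\sX)$ depends only on the dimension vector of $A$ and the terms of $\sX$.
On modules it is the skew form
\begin{equation}\label{eq:euler}
 \chi(A,B)=\sum_{p\to q}(\dim A_q\dim B_p-\dim A_p\dim B_q).
\end{equation}

Let $\Gamma^j$ be local cohomology at the ideal $(u,v,w)$, and $\Gamma=\Gamma^0$. Call $\sX$ \emph{short} if it can be
represented in degrees $[-3,-1]$ and $X=\Gamma\sX$ is finite-dimensional. Then $X^*$ is the cokernel of the
transpose of the first differential, $\Hom(A,\sX)=\Hom(A,X)$, and
\begin{equation}\label{eq:low}
 0\to\Ext^1(A,X)\to\Ext^1(A,\sX)\to\Hom(A,\Gamma^1\sX)
\end{equation}
is exact. For $M\subset X$ we denote the cone of $M\to\sX$ by $\sX/M$. Testing against simple modules shows
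that $\sX/M$ is short, with $\Gamma(\sX/M)=X/M$, and that a short complex with $\Gamma=0$ can be represented in degrees
$[-2,-1]$. Applying this to $\sX/X$, we get for every $\sX'$ in degrees $\le-1$
\begin{equation}\label{eq:short}
 \Ext^1(\sX,\sX')\twoheadrightarrow\Ext^1(X,\sX'),\qquad
 \Ext^2(\sX,\sX')\simeq\Ext^2(X,\sX')\simeq\Hom(H^{-1}\sX',X)^*.
\end{equation}
The modules $A$ with $\Ext^2(A,\sX)=\Hom(H^{-1}\sX,A)^*=0$ form a torsion-free class $\cF(\sX)$. By \eqref{eq:short},
\begin{equation}\label{eq:onto}
 \Ext^1(\sX,\sX)\twoheadrightarrow\Ext^1(M,\sX)\qquad\text{if }M\subset X\text{ and }X/M\in\cF(\sX).
\end{equation}
A short complex is \emph{unobstructed} if $\Ext^2(\sX,\sX)=0$, that is, if $X\in\cF(\sX)$.

\subsection{Generic complexes}
Let $\partial$ be a derivation of the field $\C$. Applying $\partial$ to the coefficients of the differential gives a
Kodaira--Spencer class $\kappa_\partial(\sX)\in\Ext^1(\sX,\sX)$. By the Leibniz rule, these classes commute with all
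morphisms. For a module, $\kappa_\partial$ is the self-extension obtained by applying $\partial$ to the matrices of $u,v,w$.

We call $\sX$ \emph{generic} if it is unobstructed and $\partial\mapsto\kappa_\partial(\sX)$ is surjective. Two generic
complexes $\sX,\sY$ are \emph{independent} if $\partial\mapsto(\kappa_\partial(\sX),\kappa_\partial(\sY))$ is surjective.

\begin{lemma}\label{lem:transfer}
Let $\sX$ be unobstructed, and let $M\subset X$ satisfy $X/M\in\cF(\sX)$ and $\Hom(M,X/M)=0$.
Then $\sX'=\sX/M$ is unobstructed. Suppose that one of $\sX,\sX'$ is generic. Then there is an isomorphism
$\Ext^1(\sX,\sX)\simeq\Ext^1(\sX',\sX')$ matching the classes $\kappa_\partial$, so both are generic. Moreover,
$\Ext^j(M,M)\simeq\Ext^j(M,\sX)$ for $j=0,1$.
\end{lemma}

\begin{proof}
The group $\Ext^2(X/M,\sX')$ embeds in $\Ext^3(X/M,M)=0$, which gives the first claim. Consider the triangle
$M\xrightarrow{a}\sX\xrightarrow{b}\sX'\xrightarrow{c}M[1]$. The maps
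\[
 b_*:\Ext^1(M,\sX)\to\Ext^1(M,\sX'),\qquad b^*:\Ext^2(\sX',M)\to\Ext^2(\sX,M)
\]
are dual to each other. By \eqref{eq:onto} the source of $b_*$ consists of the classes $\xi a$ with $\xi\in\Ext^1(\sX,\sX)$.
Since $\Ext^2(\sX',\sX)=0$, the source of $b^*$ consists of the classes $c\xi'$ with $\xi'\in\Ext^1(\sX',\sX')$.
By naturality of $\kappa_\partial$, we have $b_*=0$ if $\sX$ is generic and $b^*=0$ if $\sX'$ is generic. So both maps vanish.

It follows that $\xi\mapsto b\xi$ and $\xi'\mapsto\xi'b$ have the same image in $\Ext^1(\sX,\sX')$. They are injective, because
$\Ext^1(\sX,M)=0$ and $\Hom(M,\sX')=0$. The last claim follows from $b_*=0$ and $\Hom(M,\sX')=0$.
\end{proof}

\subsection{The binary operation}\label{ss:binary}
Fix multisegments $\m,\n$ for the rest of the paper. Identify a segment $[a,b]$ with $(a,b)\in\Z^2$.
Let $\Omega$ be the set of segments inside a fixed interval that contains all segments of $\m$ and $\n$.
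Let $W_1,W_2$ be the $\Z^2$-graded spaces whose graded dimensions are the multiplicities in $\m,\n$.

The maps $[a+1,b]\hookrightarrow[a,b]$ and $[a,b+1]\twoheadrightarrow[a,b]$ of interval modules identify contravariant
linear functors on $Q$-modules with graded $\C[u,v]$-modules supported on $a\le b$. A $\Pi$-structure on a $Q$-module
is a morphism to its shift by $[a,b]\mapsto[a+1,b+1]$. On $\mathbf M(\m)$ and $\mathbf M(\n)$ such morphisms are
given by families
\[
 \xi^\nu_{kl}\in\End(W_\nu),\qquad\deg\xi^\nu_{kl}=(-k-1,-l-1),\qquad k,l\ge0,\quad\nu=1,2,
\]
some of whose entries are redundant; see \cite[\S2.3]{LM25}. We choose all entries algebraically independent over $\Q$.

These structures define an action of $w$ on the functors $\Hom_Q(-,\mathbf M(\m))$ and $\Ext^1_Q(-,\mathbf M(\n))$.
By Yoneda's lemma, a class in $\Ext^1_Q(\mathbf M(\m),\mathbf M(\n))$ is a $\C[u,v]$-linear map from the first
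functor to the second. Its image is supported on $\Omega$. The class comes from an extension of $\Pi$-modules
exactly when it intertwines the two $\Pi$-structures, that is, when the map commutes with $w$. So these classes form the space
\[
 \cH=\Hom(\bar X,Y),\qquad h=\dim\cH,
\]
where $\bar X$ is the largest quotient of the first functor supported on $\Omega$, and $Y$ is the largest such submodule
of the second. Over $\C[u,v]$ the two functors are respectively projective and injective among functors.
Hence for a module $V$ supported on $\Omega$,
\begin{equation}\label{eq:framing}
\begin{aligned}
 \Hom(\bar X,V)&=\bigl\{\alpha_1:W_1\to V\text{ of degree }(0,0)\ :\ w\alpha_1=\textstyle\sum u^kv^l\alpha_1\xi^1_{kl}\bigr\},\\
 \Hom(V,Y)&=\bigl\{\beta_2:V\to W_2\text{ of degree }(1,1)\ :\ \beta_2w=\textstyle\sum\xi^2_{kl}\beta_2u^kv^l\bigr\}.
\end{aligned}
\end{equation}

Fix a very general $\zeta\in\cH$ and let $I$ be its image. Applying $\Hom_Q([a,b],-)$ to the extension $\zeta$ and to the
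almost split sequences gives
\begin{equation}\label{eq:star}
 \m*\n=\m+\n-\mathfrak r(\underline{\dim}\,I),\qquad
 \mathfrak r(\bd)=\sum\bd_{(a,b)}\bigl([a,b]+[a+1,b+1]-[a+1,b]-[a,b+1]\bigr),
\end{equation}
where empty segments are omitted.

The module $\bar X$ is generated by $W_1$, subject to the relations in \eqref{eq:framing} and to finitely many monomial relations
in degrees outside $\Omega$. Let $\sP$ be this presentation, placed in degrees $[-2,-1]$, so that $H^{-1}\sP=\bar X$.
Let $\sY$ be the transpose of the analogous presentation of $Y^*$, placed in degrees $[-3,-2]$, so that $\Gamma\sY=Y$.
The group $\Ext^1(\sP,\sP)$ is the cokernel of the first linear system in \eqref{eq:framing} for $V=\bar X$.
It is spanned by the variations of $\xi^1$, because $W_1$ generates $\bar X$ under $u$ and $v$. The same applies to $\sY$.
Thus $\sP$ and $\sY$ are generic and independent.

Note that $\chi(V,\sP)$ and $\chi(V,\sY)$ count unknowns minus equations in the two systems \eqref{eq:framing}. We put
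\begin{equation}\label{eq:lambda}
 \lambda=h-\chi(I,\sP)-\chi(I,\sY).
\end{equation}

\subsection{Representations}\label{ss:reps}
Let $W=W_1\oplus W_2$, and let $V$ be a graded space of dimension vector $\bd$ supported on $\Omega$. Consider
operators $u,v$ on $V$ and maps $\alpha:W\to V$, $\beta:V\to W$, of the degrees above, such that $[u,v]+\alpha\beta=0$
and $\alpha(W)$ generates $V$ under $u,v$. Their isomorphism classes form Nakajima's graded quiver variety $\fM(\bd)$
of type $A$ \cite{Nak}. It is smooth, the equation being transversal. It has a projective map $\varpi$ to an affine
variety $\fM_0$, whose coordinates are the entries of the maps $\beta u^kv^l\alpha$.

The strata of $\fM_0$ are indexed by the multisegments $\kk=\m+\n-\mathfrak r(\bd)$. The stratum $\kk$ is open in
$\varpi(\fM(\bd))$, and $\varpi$ is an isomorphism over it. Its preimage is the locus where $\ker\beta$ contains no nonzero
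graded subspace stable under $u,v$. The intersection complex $\IC_\kk$ of the stratum is a summand of
$\varpi_*\C[\dim\fM(\bd)]$.

Scaling $W_1$ defines a $\C^\times$-action on $\fM_0$. Let $\iota:\fM_0^+\hookrightarrow\fM_0$ be the locus where all paths
from $W_2$ to $W_1$ vanish, and let $p$ be its contraction onto the fixed locus. Put $\Res=p_*\iota^!$.
By \cite{Bra}, $\Res\IC_\kk$ is a sum of shifts of simple perverse sheaves. Let $\mu_j(\kk)$ be the multiplicity in it of
the skyscraper sheaf $\C_0[j]$ at the origin. The representation theory that we need is the following known fact.

\begin{theorem}\label{thm:input}
Suppose that $\mu_j(\kk)\ne0$, and that $\mu_{j'}(\kk')=0$ for all $j'>j$ and all $\kk'$.
Then $Z(\kk)$ embeds in $Z(\m)\times Z(\n)$.
\end{theorem}

Indeed, up to a power of $q$ independent of $\kk$, the polynomials $\sum_j\mu_j(\kk)q^{\pm j}$ are the structure constants
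of the quantum Grothendieck ring \cite{VV03}, and hence of the dual canonical basis \cite[Theorem 6.1 and \S9]{HL}.
By \cite{VV11} they are the graded multiplicities in a convolution product of two simple modules over a quiver Hecke algebra.
That algebra is graded Morita equivalent to a nonnegatively graded one which is semisimple in degree zero.
So the composition factors of highest degree form a semisimple submodule. On forgetting the grading, the product
corresponds to $Z(\m)\times Z(\n)$; see \cite{Gur}. The sign in $q^{\pm j}$ is universal, and is fixed by the example
$\m=[0,0]$, $\n=[1,1]$. There $\fM_0=\fM_0^+=\mathbb A^1$ and $\mu_1([0,1])=\mu_0(\m+\n)=1$, while $Z([0,1])$ is the socle.

\section{Saturation}\label{sec:sat}

\subsection{Bricks}
Let $A$ be a module. For a face $f$ of the triangulation, let $A_f$ be the restriction of $A$ to the $3$-cycle $f$.
For an edge $e:p\to q$, let $A_e$ be the representation $A_p\rightleftarrows A_q$ given by the variable $e$ and by the product of the
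other two variables. An extension is \emph{locally split} if it splits on each face. Such extensions form an exact
structure, with extension groups $\Els\subset\Ext^1$. Nilpotent representations of a $3$-cycle are defined over $\Q$, so
\begin{equation}\label{eq:ksls}
 \kappa_\partial(A)\in\Els(A,A).
\end{equation}

\begin{lemma}\label{lem:brick}
Let $B$ be a brick. Then $\Els(-,B)$ and $\Els(B,-)$ are right exact on the exact category of iterated locally
split self-extensions of $B$.
\end{lemma}

\begin{proof}
For modules $A,A'$ consider the complex, in degrees $0,1,2$,
\[
 \mathcal C(A,A'):\quad\bigoplus_f\Hom(A_f,A'_f)\to\bigoplus_e\Hom(A_e,A'_e)\to\bigoplus_p\Hom(A_p,A'_p),
\]
whose maps are restrictions with the signs of the cellular boundary. It takes locally split sequences in either
variable to short exact sequences of complexes. Clearly $H^0=\Hom(A,A')$.

We claim that $H^1=\Els(A,A')$. Splittings of an extension on the faces differ along the edges by a cocycle, which is a coboundary
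exactly when the extension splits. Conversely, let $(g_e)$ be a cocycle. Going round each vertex $p$, choose maps
$\psi_{f,p}:A_p\to A'_p$ whose differences across the edges are the $g_e$. On each face $f$, conjugate the split structure on
$A'\oplus A$ by $1+\psi_f$. The two faces containing an edge $e$ induce the same structure on it, because $g_e$ is a morphism.
So we obtain a module, and the claim follows.

It remains to prove $H^2\mathcal C(B,B)=0$. An element of the dual space is a family $x_p\in\End(B_p)$ such that
\[
 \tr(x_pg_p)=\tr(x_qg_q)\qquad\text{for all }e:p\to q\text{ and }g\in\End(B_e).
\]
As $t$ is a nilpotent endomorphism of $B$, it acts by zero. Hence $(ke,ek)\in\End(B_e)$ for \emph{every} linear map
$k:B_q\to B_p$. It follows that $ex_p=x_qe$. So $x$ is an endomorphism of $B$, and therefore a scalar.
Taking $g=1$ on an edge with $B_p\ne0=B_q$, we get $x=0$.
\end{proof}

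\subsection{Towers}
A \emph{tower} over a complex $\sX$ is a sequence of complexes $\sX^{(n)}$, with $\sX^{(1)}=\sX$, together with triangles
\[
 \sX\to\sX^{(n+1)}\to\sX^{(n)}\xrightarrow{\tau_n}\sX[1].
\]
Every iterated self-extension of $\sX$ occurs in a tower.

\begin{lemma}\label{lem:lift}
Let $M$ be a module and let $\EE$ be one of $0$, $\Els$, $\Ext^1$. Assume that $\EE(-,M)$ is right exact on iterated
$\EE$-extensions of $M$. Let $\iota:M\to\sX$ induce a surjection $\EE(M,M)\to\Ext^1(M,\sX)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every tower over $\sX$ there are a tower of modules $M^{(n)}$ over $M$ and compatible maps
$\iota_n:M^{(n)}\to\sX^{(n)}$, with $\iota_1=\iota$, whose cones form a tower.
\item Let $\psi:\sV\to M$ be such that $\EE(M,M)\to\Ext^1(\sV,M)\oplus\Ext^1(M,\sX)$ is surjective. Then we can arrange that
$\psi$ lifts to every $M^{(n)}$.
\end{enumerate}
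\end{lemma}

\begin{proof}
By right exactness and induction, $\EE(U,M)\to\Ext^1(U,\sX)$ is onto for every iterated $\EE$-extension $U$ of $M$.
Given $\iota_n$, choose $\xi\in\EE(M^{(n)},M)$ with $\iota\xi=\tau_n\iota_n$. Let $M^{(n+1)}$ be its middle term, and get
$\iota_{n+1}$ from the $3\times3$ lemma. In (ii), let $\psi_n$ lift $\psi$. Adding to $\xi$ the pullback of a suitable class
in $\EE(M,M)$ killed by $\iota$, we achieve $\xi\psi_n=0$. Then $\psi_n$ lifts to $M^{(n+1)}$.
\end{proof}

\subsection{A vanishing theorem}
Let $\bar T$ be the largest submodule of $\bar X$ with $\Hom(\bar T,Y)=0$, and put $X=\bar X/\bar T$.
Thus $\cH=\Hom(X,Y)$, and every nonzero submodule of $X$ has a nonzero map to $Y$.

\begin{proposition}\label{prop:vanish}
We have $\Ext^1(X,\sY)=0$.
\end{proposition}

\begin{proof}
Put $y=\sY[-2]$, a complex in degrees $[-1,0]$. The modules $A$ with $\Ext^1(A,\sY)=\Hom(y,A)^*=0$ form a torsion-free class.
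In this proof, torsion refers to the corresponding torsion pair. Let $T$ be the torsion part of $\bar X$. It suffices
to show that $\Hom(T,Y)=0$. For then $T\subset\bar T$ and $\Hom(\bar T/T,Y)=0$, so that $\Ext^1(X,\sY)$ embeds in
$\Ext^1(\bar X/T,\sY)=0$.

We first show that
\begin{equation}\label{eq:wong}
 \text{a map $T\to\sY$ which lifts to every term of every tower over $\sY$ is zero.}
\end{equation}
Let $\hat y$ be zero or an iterated self-extension of $y$, with a map to $T$ whose image $T'$ is as large as possible.
Since $y$ has two terms, $\Ext^1(y,\hat y)\to\Ext^1(y,T')$ is onto. A nonzero map $y\to T/T'$ would therefore give an
extension of $y$ by $\hat y$ with a larger image. Hence $T'=T$. So every class in $\Ext^1(y,T)$ comes from
$\Ext^1(y,\hat y)$, and pulls back to zero on the corresponding extension of $y$ by $\hat y$.
As $\Hom(T,\sY)=\Ext^1(y,T)^*$, this proves \eqref{eq:wong}.

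Suppose that $\Hom(T,Y)\ne0$. Among the surjections $\psi:T\to B$ with torsion kernel and $\Hom(B,Y)\ne0$, choose one with
$\dim B$ minimal. Then every nonzero $\iota:B\to Y$ has torsion-free kernel. Fix such an $\iota$.
If $B$ were not a brick, there would be nonzero endomorphisms $x,x'$ with $xx'=0$. Their images are torsion. So $\iota x$ would be nonzero
and would kill the torsion module $x'(B)$, which is impossible. Thus $B$ is a brick.

Let $\sX'$ be the fibre of $\sP\to(\bar X/T)[1]$. It is short, with $\Gamma\sX'=\bar X/T$ and $H^{-1}\sX'=T$, hence unobstructed.
By Lemma~\ref{lem:transfer} it is generic and independent of $\sY$. View $\psi$ as a map $\sX'[-1]\to B$. Both maps
\[
 \Ext^1(\sX',\sX')\to\Ext^1(\sX'[-1],B),\qquad\Ext^1(\sY,\sY)\to\Ext^1(B,\sY)
\]
are surjective. Indeed, by \eqref{eq:short} the first cokernel embeds in $\Hom(\ker\psi,\bar X/T)^*=0$.
By \eqref{eq:short} and the right exactness of $\Ext^1(-,\sY)$, the second cokernel is $\Ext^1(\ker\iota,\sY)=0$.
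By independence and \eqref{eq:ksls}, $\Els(B,B)$ maps onto the direct sum of the two targets.
Lemmas~\ref{lem:brick} and~\ref{lem:lift} now show that $\iota\psi\ne0$ lifts along every tower, contrary to \eqref{eq:wong}.
\end{proof}

\subsection{Persistence}

\begin{proposition}\label{prop:persist}
If $\sV$ is generic, then $\dim\Gamma\sV^{(n)}=n\dim\Gamma\sV$ for every tower over $\sV$.
\end{proposition}

\begin{proof}
We use induction on the dimension of $V=\Gamma\sV$, the case $V=0$ being clear. Let $\cF_0\subset\cF(\sV)$ be the torsion-free class
generated by $V$, and let $\cF_1$ be a maximal proper torsion-free subclass. By \cite[Theorem 3.3]{DIRRT}, the
modules in $\cF_0$ without nonzero maps to $\cF_1$ are the iterated self-extensions of a single brick $B$.
This applies to the torsion part $M\ne0$ of $V$ with respect to $\cF_1$. By Lemma~\ref{lem:transfer}, $\sV/M$ is generic.
It suffices to check that Lemma~\ref{lem:lift} applies to $M\to\sV$ for some $\EE$. For then
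$\Gamma\sV^{(n)}$ is an extension of $\Gamma((\sV/M)^{(n)})$ by $M^{(n)}$, and we conclude by induction.

Choose $B\subset M$. Then $V/B\in\cF_0$, so by \eqref{eq:onto} and \eqref{eq:ksls} the map $\Els(B,B)\to\Ext^1(B,\sV)$ is onto.
Let $d\ge e$ be the dimensions of its source and target, and let $k=\hom(B,\sV)\ge1$.
If $e=0$, then $\Ext^1(M,\sV)=0$ and we take $\EE=0$. Assume from now on that $e\ge1$.

Let $U$ be an iterated locally split extension of $\ell$ copies of $B$ with $\hom(U,B)=1$. By Lemma~\ref{lem:brick},
$r=\dim\Els(U,B)=1+\ell(d-1)$. The universal locally split extension of $U$ by $B^r$ is another module of the same kind.
So $\ell$ can be made arbitrarily large. Put $\mathcal E(U)=\Ext^1(U,B)/\Els(U,B)$. The triangle $B\to\sV\to\sV/B$ gives
\begin{equation}\label{eq:count}
 \hom(U,V/B)\ge\chi(U,\sV)+\ext^1(U,B)-1=\ell\bigl((k-1)+(d-e)\bigr)+\dim\mathcal E(U).
\end{equation}
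The left side equals $\hom(U,M/B)$, which is bounded since $\hom(U,B)=1$. Hence $k=1$ and $d=e$.

Suppose that $d\ge2$. Put $\mathcal E'(U)=(\Ext^1(B,U)/\Els(B,U))^*$. Consider a locally split sequence $0\to U'\to U\to U''\to0$
of iterated locally split self-extensions of $B$. By Lemma~\ref{lem:brick}, the groups $\Hom$ and $\Els$ form an exact subsequence of the
long exact sequence of $\Ext^*(-,B)$. Dually, there is an exact quotient sequence in degrees $2$ and $3$. What remains is an exact sequence
\[
 0\to\mathcal E(U'')\to\mathcal E(U)\to\mathcal E(U')\to\mathcal E'(U'')\to\mathcal E'(U)\to\mathcal E'(U')\to0 .
\]
By induction $\dim\mathcal E(U)=\dim\mathcal E'(U)$, and this is at least $r\dim\mathcal E(B)$ if $U'=B^r$.
In the universal extensions above $r$ is unbounded, so \eqref{eq:count} forces $\mathcal E(B)=0$.
Thus $\Ext^j(B,B)\simeq\Ext^j(B,\sV)$ for $j=0,1$, whence $\Hom(B,V/B)=0$ and $M=B$. We take $\EE=\Els$.

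Suppose finally that $d=1$. Then $\chi(M,\sV)=0$. By Lemma~\ref{lem:transfer} and \eqref{eq:onto}, $\delta(M)=0$ and every class in
$\Ext^1(M,M)$ has the form $\kappa_\partial$. Such a class is tangent to the formal arc $M_\epsilon=\exp(\epsilon\partial)M$.
So $\Rep_{\bd}$ is smooth at $M$, of dimension $\dim G_{\bd}$, where $\bd=\underline{\dim}\,M$.
Choose $\partial$ with $\kappa_\partial(B)\ne0$. Then $\Hom(B,B_\epsilon)=0$ over $\C((\epsilon))$, because a nonzero map could be
rescaled to an isomorphism over $\C[[\epsilon]]$. Hence $\Hom(M,M_\epsilon)=0$, and two general modules in the component of $M$
have no nonzero maps between them. The direct sums of $n$ such modules therefore fill a subset of $\Rep_{n\bd}$ of dimension
$\dim G_{n\bd}$, which is the tangent dimension at $M^n$.

So $\Rep_{n\bd}$ is smooth of this dimension at $M^n$, and at every iterated self-extension $U$ of $M$.
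That is, $\delta(U)=0$. The function $\hom-\ext^1$ is superadditive on exact sequences in each variable,
hence nonnegative on pairs of such modules. From $\delta(U\oplus M)=0$ we get $\hom(U,M)=\ext^1(U,M)$.
It follows that $\Ext^1(-,M)$ is right exact on these modules, and we take $\EE=\Ext^1$.
\end{proof}

\subsection{Multiples}\label{ss:multiples}
From now on $\sX$ denotes the fibre of $\sP\to X[1]$, so that $\Gamma\sX=X$, $H^{-1}\sX=\bar T$ and $\sX/X=\sP$.
By Lemma~\ref{lem:transfer} it is generic and independent of $\sY$. As $\Ext^1(\sP,\sY)=0$ for degree reasons,
every map $X\to Y$ lifts to $\sX\to\sY$. Proposition~\ref{prop:vanish} and \eqref{eq:short} give $h=\chi(X,\sY)$ and
\begin{gather}
 \Ext^1(\sX,\sY)=0,\qquad\Ext^2(\sX\oplus\sY,\sX\oplus\sY)=0,\label{eq:matched}\\
 \chi(A,\sY)>0\quad\text{for }0\ne A\subset\Gamma\sX.\label{eq:positive}
\end{gather}

Represent $\sX$ and $\sY$ in degrees $[-3,-1]$ and $[-3,-2]$. For $a,b\ge0$ consider triples $(\sX',\sY',f)$, where $\sX',\sY'$ have the same
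terms as $\sX^a,\sY^b$ and satisfy \eqref{eq:matched}, and $f:\sX'\to\sY'$ is a chain map. These are $\C[[t]]$-points of a
scheme of finite type over $\Q[t]$. Condition \eqref{eq:matched} is an open condition modulo $t$, and it kills the obstructions to
deforming the triple. So the triples form an inverse limit of affine bundles over a smooth variety. Let $\fD_{a,b}$ be the
irreducible component containing $(\sX^a,\sY^b,0)$.

If $\sX'$ is short, the fibre $\sZ$ of $f$ is unobstructed and $\Gamma\sZ=\ker\Gamma f$. Since $\Ext^2(\sY',\sX')=0$, every self-extension of $\sZ$
comes from a first order deformation of the triple. Consequently, $\sZ$ is generic if $\sX',\sY'$ are generic and independent and $f$
is very general. This applies to the pair $\sX,\sY$ itself. It also applies to a very general member of $\fD_{a,b}$, at which every
tangent vector is induced by a derivation of $\C$.

The function $\dim\Gamma$ is upper semicontinuous in families. If $\sV$ is generic, it is locally constant at $\sV^k$.
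Indeed, the reduction modulo $\epsilon^n$ of a formal arc through $\sV^k$ is an iterated extension of $kn$ copies of $\sV$.
So by Proposition~\ref{prop:persist}, the cokernel which computes $\Gamma^*$ along the arc is free over $\C[[\epsilon]]$.
We may therefore shrink $\fD_{a,b}$ to the dense open subset where $\dim\Gamma\sX'=a\dim X$, $\dim\Gamma\sY'=b\dim Y$, and
\eqref{eq:positive} holds. These subsets are stable under direct sums. Applying the same remark to the complexes $\sZ$, we obtain the following.

\begin{corollary}\label{cor:rho}
Let $\rho(a,b)$ be the maximal rank of $\Gamma f$ on $\fD_{a,b}$. Then $\rho$ is superadditive,
$\rho(1,1)=\dim I$, and $\rho(ka,kb)=k\rho(a,b)$ for all $k\ge1$.
\end{corollary}

Thus $\rho$ extends to a concave homogeneous function on $\Q_{\ge0}^2$, with $0\le\rho\le\min(a\dim X,b\dim Y)$.
It is the minimum of finitely many linear forms. To see this, take lattice points $p,p'$. The sequence $\rho(kp+p')-k\rho(p)$
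is nondecreasing, bounded and integral, so it is eventually constant. Hence $\rho$ is linear on a two-dimensional cone
containing $p$. That linear form is integral and majorizes $\rho$, so its coefficients lie in $[0,\dim X]$ and $[0,\dim Y]$.

\section{Rigid layers and null varieties}\label{sec:null}

\subsection{A canonical filtration}
Choose $N\ge1$ such that every ray along which $\rho$ bends contains a point $(a,b)$ with $a,b$ dividing $N$.
Let $\sX_0,\sY_0$ come from a very general member of $\fD_{N,N}$, and put $X_0=\Gamma\sX_0$, $Y_0=\Gamma\sY_0$.

Regard $\Hom(X_0,Y_0)\otimes X_0\to Y_0$ as a representation of a generalized Kronecker quiver. Its Harder--Narasimhan
filtration is stable under endomorphisms, so it consists of pairs of graded submodules
\[
 0=(X_{[0]},Y_{[0]})\subset\dots\subset(X_{[r]},Y_{[r]}),\qquad X_{[r]}=X_0 .
\]
The layers $(M_i,M_i')$ are semistable, and the slopes $\epsilon_i=\dim M'_i/\dim M_i$ increase strictly. We have omitted a
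possible last layer of infinite slope. Put $\epsilon_0=0$ and $\epsilon_{r+1}=\infty$.

Semistability is detected by a determinantal semi-invariant \cite{King,DW}. Hence for each $i$, some map $X_0^a\to Y_0^b$
with $b>0$ induces an isomorphism $M_i^a\to M_i'^{\,b}$. Taking direct sums, we find $e\ge1$ with the following property.
For all $a,b$ divisible by $e$, a very general $f_{a,b}:\sX_0^a\to\sY_0^b$ induces on the $i$-th layer a split surjection if
$a\ge\epsilon_ib$, and an injection if $a\le\epsilon_ib$. The rank of $\Gamma f_{a,b}$ is then
\[
 \sigma(a,b)=\sum_i\min(a\dim M_i,\,b\dim M'_i).
\]

We claim that $\sigma=N\rho$. Clearly $\sigma\le N\rho$. If $a,b$ divide $N$, specialize $\sX_0,\sY_0$ to $\sX'^{\,N/a},\sY'^{\,N/b}$,
where $\sX',\sY'$ come from a very general member of $\fD_{a,b}$. This gives $\sigma(a,b)\ge N\rho(a,b)$.
The claim follows from the concavity of $\sigma$ and the choice of $N$.

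From now on $a,b$ are divisible by $e$. Put
\[
 \sX_i=\sX_0/X_{[i]},\qquad\sY_i=\sY_0/Y_{[i]},\qquad A_i=\Gamma\sX_i=X_0/X_{[i]},\qquad B_i=H^{-1}\sY_i=Y_{[i]}.
\]
Let $\sZ_i^{a,b}$ be the fibre of the map $\sX_i^a\to\sY_i^b$ induced by $f_{a,b}$. For $a\ge\epsilon_ib$ we have
\begin{equation}\label{eq:Zstep}
 \sZ_i^{a,b}\simeq\sZ_{i-1}^{a,b}/\ker(M_i^a\to M_i'^{\,b}),
\end{equation}
so this complex is short. Fix $(a_i,b_i)$ with $b_i>0$ and $a_i=\epsilon_ib_i$, and put $\sU_i=\sZ_i^{a_i,b_i}$. For $i\ge1$ we also have
$\sU_i\simeq\sZ_{i-1}^{a_i,b_i}$. As $\Gamma\sU_i=0$, the complex $\sU_i$ lies in degrees $[-2,-1]$. Put
\[
 \theta_i=\chi(-,\sU_i)=\ext^2(-,\sU_i)-\ext^1(-,\sU_i),\qquad\cW_i=\{S:\Ext^*(S,\sU_i)=0\}.
\]
The vanishing of $\Ext^2(-,\sU_i)$ passes to submodules, and that of $\Ext^1(-,\sU_i)$ to quotients. So $\theta_i\le0$ on the submodules of any
$S\in\cW_i$, and $\cW_i$ is a Serre subcategory of the category of $\theta_i$-semistable modules. Membership in $\cW_i$ is an open condition.

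\begin{proposition}\label{prop:layers}
Let $1\le i\le r$, and let $\sV$ stand for $\sX$ or $\sY$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\epsilon_i>0$, $M_i\in\cW_i$ and $\Ext^1(M_i,\sV_{i-1})=0$.
\item For $S\in\cW_i$ we have $\Ext^2(S,\sV_{i-1})=0$ and $\Hom(S,\sV_i)=0$.
\item The form $\theta_i$ is negative on the nonzero submodules of $A_i$, and positive on the nonzero quotients of $B_{i-1}$.
\end{enumerate}
\end{proposition}

In particular $\Ext^1(M_i,M_i)=0$, so the layers are rigid.

\begin{proof}
Call a short complex $\sZ$ \emph{steady} if every class in $\Ext^1(\sZ,\sZ)$ induces the zero map $\Gamma\sZ\to\Gamma^1\sZ$.
If $\sZ$ is steady and unobstructed and $K=\Gamma\sZ$, then \eqref{eq:low} and \eqref{eq:short} give
\begin{equation}\label{eq:steady}
 \chi(K,\sZ)=-\delta(K).
\end{equation}
We prove the proposition by induction, together with the statement
\[
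 (*_i)\qquad\text{$(\sX_i,\sY_i)$ satisfies \eqref{eq:matched}, and $\sZ_i^{a,b}$ is steady for $a\ge\epsilon_ib$.}
\]
A self-extension of $\sZ_0^{a,b}$ comes from a member of $\fD_{2Na,2Nb}$, whose rank is at most
$2N\rho(a,b)=2\sigma(a,b)$. So its $\Gamma$ has twice the dimension of $\Gamma\sZ_0^{a,b}$. This proves $(*_0)$.
Note that $(*_i)$ implies, for $\sZ=\sZ_i^{a,b}$ with $a\ge\epsilon_ib$, that $\sZ$ is unobstructed and
\begin{equation}\label{eq:consequence}
 \Ext^2(A_i,\sZ)=\Ext^2(\sX_i,\sZ)=0,\qquad\Ext^1(\sZ,\sY_i)=0 .
\end{equation}

Assume $(*_{i-1})$. For $(a,b)=(ka_i+e,kb_i)$ with $k$ large, $K=\Gamma\sZ_{i-1}^{a,b}$ is isomorphic to $M_i^e$.
By \eqref{eq:steady}, $k\theta_i(K)+e\chi(K,\sX_{i-1})$ does not depend on $k$. Hence $\theta_i(M_i)=0$.
For $i=1$ this excludes $\epsilon_1=0$, by \eqref{eq:positive}. As $M_i\subset A_{i-1}$, \eqref{eq:consequence} gives $\Ext^2(M_i,\sU_i)=0$.
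So $M_i\in\cW_i$.

For $S\in\cW_i$ and all $j$, the triangle of $\sU_i$ gives
\[
 a_i\ext^j(S,\sX_{i-1})=b_i\ext^j(S,\sY_{i-1}).
\]
If moreover $\Ext^{j+1}(S,\sU_{i-1})=0$, the triangle of $\sU_{i-1}$ gives
\[
 a_{i-1}\ext^j(S,\sX_{i-1})\ge b_{i-1}\ext^j(S,\sY_{i-1}).
\]
Since $\epsilon_{i-1}<\epsilon_i$, both groups then vanish. This applies to $j=2$ and any $S$, and by \eqref{eq:consequence} to $j=1$ and $S=M_i$.
Similarly $a_i\hom(S,\sX_i)=b_i\hom(S,\sY_i)$, while $\Gamma\sX_i^a$ embeds in $\Gamma\sY_i^b$ for some $a>\epsilon_ib$. So these groups vanish too.
This proves (i) and (ii).

Next we prove $(*_i)$. The modules $M_i,M'_i$ have the same indecomposable summands. By (i) and (ii), $\Ext^j(\sV_{i-1},M_i)=0$ for $j\ne3$,
and $\Ext^3(\sV_i,M_i)=0$. Let $\sV'$ also stand for $\sX$ or $\sY$. The long exact sequences show successively that
\[
 \Ext^2(\sV_i,\sV'_{i-1}),\quad\Ext^2(\sV_i,\sV'_i),\quad\Ext^1(\sX_{i-1},\sY_i),\quad\Ext^1(\sX_i,\sY_i)
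\]
vanish. For $a\ge\epsilon_ib$, the map $\Hom(M_i,\sX_{i-1}^a)\to\Hom(M_i,\sY_{i-1}^b)$ is onto, by (ii) and the split surjection on the $i$-th layer.
Hence $\Ext^2(\sZ_{i-1}^{a,b},M_i)=\Ext^1(M_i,\sZ^{a,b}_{i-1})^*=0$. By \eqref{eq:Zstep}, every self-extension class of $\sZ_i^{a,b}$ is therefore
compatible with one of $\sZ_{i-1}^{a,b}$. Since $\Gamma\sZ_{i-1}^{a,b}\to\Gamma\sZ_i^{a,b}$ is onto, steadiness is inherited.

Finally, \eqref{eq:consequence} gives $\Ext^2(A_i,\sU_i)=0$. It also gives $\Ext^1(B_{i-1},\sU_i)=0$, because the dual group
$\Ext^2(\sU_i,B_{i-1})$ is a quotient of $\Ext^1(\sU_i,\sY_{i-1})$. So the weak inequalities in (iii) hold. A submodule or quotient $S$
for which equality holds lies in $\cW_i$. It is zero by (ii), as $\Ext^2(S,\sY_{i-1})=\Hom(B_{i-1},S)^*$.
\end{proof}

\subsection{Null varieties}
A \emph{null variety} for a module $M$ of dimension vector $\bd$ is a closed irreducible $G_{\bd}$-stable subvariety
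$\cL\subset\Phi^{-1}(0)\subset E_{\bd}$ which contains $M$ as a smooth point. Its \emph{index} is
\[
 \ind\cL=2\dim\cL-\dim E_{\bd}-\dim G_{\bd}.
\]
The space $T_M\cL$ is isotropic for the Hessian of $\Phi$, so
\begin{equation}\label{eq:index}
 \ind\cL\le\delta(M).
\end{equation}
Write $\Phi=\sum z_kg_k$ near $M$, where the $z_k$ are local coordinates cutting out $\cL$. If equality holds in
\eqref{eq:index}, then the $z_k$ and $g_k$ together are part of a coordinate system. In particular, $\Rep_{\bd}$ is then smooth at $M$.

\begin{lemma}\label{lem:extension}
Let $0\to B\to M\to A\to0$ be exact. Assume that $\Hom(B,A)=0$ and that $B$ is the only submodule of $M$ with its dimension vector.
Given null varieties $\cL_A,\cL_B$ for $A,B$, there is one for $M$ of index $\ind\cL_A+\ind\cL_B-\chi(A,B)$.
\end{lemma}

\begin{proof}
Consider the pairs consisting of a point of $E_{\bd}$ and an invariant graded subspace, such that the induced triples on the subspace and the quotient
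lie in $\cL_B$ and $\cL_A$. This variety is smooth at $(M,B)$ and proper over $E_{\bd}$. Its fibre over $M$ is a reduced point, so
it embeds over a neighbourhood of $M$. Its image is a null variety, whose index is given by \eqref{eq:euler}.
\end{proof}

\begin{lemma}\label{lem:polystable}
Let $S_1,\dots,S_m$ be pairwise non-isomorphic modules, stable for the same rational weight, with $\chi(S_i,S_j)=0$.
Assume that each $S_i$ and each $S_i\oplus S_j$ is an isolated point of its moduli space of semistable modules.
Then every $L=\bigoplus S_i^{c_i}$ has a null variety of index $-\nd L$.
\end{lemma}

\begin{proof}
Scaling $w$ defines a $\C^\times$-action for which $\Phi$ has weight one. Being isolated, $S_i$ is fixed up to isomorphism.
So it has an auxiliary $\Z$-grading, unique up to shift, in which $u,v,w$ have degrees $0,0,1$. A choice of these gradings
lifts the action to a one-parameter subgroup $\gamma$ of $G_{\bd}\times\C^\times$ fixing $L$.

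We first show that $\Ext^1(S_i,S_j)=0$ for all $i,j$. Take $L=S_i$ or $L=S_i\oplus S_j$ with $i\ne j$. By Luna's slice theorem and the
equivariant splitting lemma, the moduli space is formally at $L$ the quotient by $\Aut L$ of the critical locus of an invariant series $c$ on
$\Ext^1(L,L)$. This series has order at least three and $\gamma$-weight one.

Let $L=S_i$, and suppose that $\Ext^1(L,L)\ne0$ has extreme weights $a_-\le a_+$. If $a_++a_-\ge1$, then $ka_++a_->1$ for $k\ge2$,
so any line of weight $a_+$ is critical. If $a_++a_-\le0$, the same holds for a line of weight $a_-$. Both contradict isolatedness.

Let $L=S_i\oplus S_j$. Now $\Ext^1(L,L)=V'\oplus V''$, with $V'=\Ext^1(S_i,S_j)$ and $V''=\Ext^1(S_j,S_i)$ of the same dimension $n$.
The terms of $c$ have bidegrees $(k,k)$ with $k\ge2$, and its critical locus lies in $V'\cup V''$. Suppose that $n>0$. Let $a_\pm$ and $b_\pm$ be the
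extreme weights of $V'$ and $V''$, and $\varsigma=a_++a_-+b_++b_-$. Counting weights as before shows the following.
If $\varsigma\le0$, a plane spanned by lowest weight vectors of $V'$ and $V''$ is critical. If $\varsigma\ge2$, or if $\varsigma=1$, $a_+>a_-$ and $b_+>b_-$,
a plane spanned by highest weight vectors is critical.

By symmetry we are left with $\varsigma=1$ and $a_+=a_-$. Then $b_+\ne b_-$ by parity, so $n\ge2$. Let $V''_\pm$ be the extreme weight spaces.
On $V'\oplus V''_+$ the critical equations are $q(x)y=0$, where $q(x):V''_+\to(V''_-)^*$ is linear and depends quadratically on $x$. If
$\dim V''_+\ge\dim V''_-$, they have a solution with $x,y\ne0$. On $V'\oplus V''_-$ there are only $\dim V''_+$ critical equations.
So if $\dim V''_+<\dim V''_-$, the critical locus has dimension greater than $n$. Every case is contradictory, hence $n=0$.

Now take any $L=\bigoplus S_i^{c_i}$. We have shown that $\Ext^1(L,L)=0$. Grade $S_i$ by the unique shift that minimizes
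$\sum(\deg-\sqrt2)^2$ over a homogeneous basis. Then any auxiliary grading of $L$ with the same graded dimension is isomorphic to ours.
Let $E_-\subset E_{\bd}$ be the sum of the nonpositive weight spaces of $\gamma$, and $P\subset G=G_{\bd}$ the corresponding parabolic subgroup.
The function $\Phi$ vanishes on $E_-$. Let $\cL$ be the image of the proper map $G\times_PE_-\to E_{\bd}$.

Choose a semi-invariant $g$, homogeneous in $w$, such that $g(L)\ne0$. The orbit $G\cdot L$ is closed in $\{g\ne0\}$, and $g$ is $\gamma$-invariant.
Let $z\in G\cdot L\cap E_-$, with weight zero part $z_0$. Then $z_0$ lies in the closure of $G\cdot L$ and $g(z_0)=g(z)\ne0$, so $z_0\in G\cdot L$.
By our choice of grading, $z_0\in G^\gamma\cdot L$. The points of $G\cdot L\cap E_-$ with weight zero part $L$ form a cell. It equals the orbit of $L$
under the unipotent radical of $P$, which is closed and has the same dimension. Hence $z\in P\cdot L$.

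Since $\Aut L\subset G^\gamma$, the fibre of our map over $L$ is thus a reduced point. So $\cL$ is smooth at $L$, with tangent space
$\mathfrak g L+E_-$, where $\mathfrak g=\operatorname{Lie}G$. The Hessian is nondegenerate on $E_{\bd}/\mathfrak gL$ and pairs the weights $k$ and $1-k$.
Therefore this tangent space is maximal isotropic, and $\ind\cL=\delta(L)=-\nd L$.
\end{proof}

\begin{lemma}\label{lem:layer}
Let $M$ be a module with $M^c\simeq M_i^{c'}$ for some $c,c'>0$. Then $M$ has a null variety of index $-\nd M$.
\end{lemma}

\begin{proof}
Take a slope function $\vartheta/\dim$ on $\cW_i$, where the coefficients of the linear form $\vartheta$ are linearly independent over $\Q$.
Modules of equal slope then have proportional dimension vectors. Let $0=F_0\subset\dots\subset F_l=M_i$ be the Harder--Narasimhan filtration in $\cW_i$,
and put $\sV=\sX_{i-1}$. By Proposition~\ref{prop:layers}, $\Ext^1(F_k,\sV)=0$, and $\Hom(F_k,\sV/F_{k'})=0$ for $k\le k'$. Hence $\Ext^1(F_{k-1},F_k)=0$.

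Put $L=F_k/F_{k-1}$ and $\sV'=\sV/F_{k-1}$. Then
\[
 \Ext^1(L,\sV')\hookrightarrow\Ext^1(F_k,\sV')\hookrightarrow\Ext^2(F_k,F_{k-1})=0 .
\]
Let $S\in\cW_i$ be semistable with the slope of $L$. Then $\Hom(S,\sV')=\Hom(S,L)$, and $\Ext^2(S,\sV')$ embeds in $\Hom(F_{k-1},S)^*=0$.
In particular
\begin{equation}\label{eq:chiL}
 \chi(L,\sV')=\nd L>0 .
\end{equation}
By proportionality $\chi(S,\sV')>0$. So every stable $S\in\cW_i$ of this slope embeds in $L$, and there are only finitely many such $S$.

In bounded dimension, (semi)stability in $\cW_i$ at this slope is (semi)stability for a rational weight: approximate $\vartheta$ minus the slope times $\dim$
by a rational form vanishing on $L$, and add a large multiple of $\theta_i$. Since $\cW_i$ is open, the stable modules above satisfy the hypotheses of
Lemma~\ref{lem:polystable}. By its proof they have no extensions. So $L$ is a direct sum of them, and has a null variety of index $-\nd L$.

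By Lemma~\ref{lem:extension}, \eqref{eq:chiL} and descending induction on $k$, the module $M_i/F_k$ has a null variety of index $-\chi(M_i/F_k,\sV/F_k)$.
For $k=0$ this index is $-\nd M_i$. For $M$ the same construction applies, with all multiplicities multiplied by $c'/c$.
Both the index and $\nd$ are multiplied by $(c'/c)^2$.
\end{proof}

\subsection{The general image}

\begin{theorem}\label{thm:null}
For some $n\ge1$ there is an irreducible family of modules containing $I^n$ whose very general member $\tilde I$ has a
null variety of index $n^2\lambda$.
\end{theorem}

\begin{proof}
Let $n=Ne$, and let $\tilde I$ be the image of $\Gamma f_{e,e}$. The triples $(\sX'^{\,e},\sY'^{\,e},f)$, with $\sX',\sY'$ coming from $\fD_{N,N}$,
form an irreducible family. It contains the $n$-fold sum of a triple lifting $\zeta$. There the rank is $n\dim I=\rho(n,n)$, which is maximal.
So near that point the images form a family as required.

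Let $j\ge0$ be maximal with $\epsilon_j\le1$. Then $B_j^e\subset\tilde I$ and $\tilde I/B_j^e\simeq A_j^e$. Thus $\tilde I$ has a filtration whose layers,
from the bottom, are $L_i=M_i'^{\,e}$ for $i\le j$ and $L_i=M_i^e$ for $i>j$.

Consider any module filtered, from the bottom, by a power of $B_{i-1}$, an object of $\cW_i$ and a power of $A_i$, some of which may be zero.
By Proposition~\ref{prop:layers}(iii), the two intermediate submodules are the smallest and the largest submodule on which $\theta_i$ is maximal.
So each of them satisfies the hypotheses of Lemma~\ref{lem:extension}. Apply this to the $B_i^e$ for $i\le j$, to the $A_{i-1}^e$ for $i>j$, and,
if $j\ge1$, to $\tilde I$. With Lemma~\ref{lem:layer} we obtain a null variety for $\tilde I$ of index
\begin{equation}\label{eq:total}
 -\sum_i\bigl(\nd L_i+\chi(I_i,L_i)\bigr),
\end{equation}
where $I_i$ is the quotient of $\tilde I$ by its first $i$ layers.

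Let $K_i$ be the kernel of $A_i^e\to I_i$, so that $K_i=0$ for $i\ge j$, and put
\[
 \lambda_i=\chi(K_i,\sY_i^e)-\chi(K_i,I_i)-\chi(I_i,\sX_i^e).
\]
Then $\lambda_r=0$. Also $\lambda_0=n^2\lambda$, by \eqref{eq:lambda} and the relations $h=\chi(X,\sY)$ and $\sP=\sX/X$.
Write $M_i^e\simeq L_i\oplus L_i'$. The modules $L_i,L_i'$ are powers of a single module, so $\chi(L_i,L_i')=0$ and $\hom(L_i,L_i')=\hom(L_i',L_i)$.
Expanding, and using Proposition~\ref{prop:layers}(i) and (ii), we find
\begin{align*}
 \lambda_{i-1}-\lambda_i&=\chi(L_i',\sY_{i-1}^e)-\chi(L_i,\sX_{i-1}^e)-\chi(I_i,L_i)\\
 &=\hom(L_i',L_i)-\hom(L_i,L_i\oplus L_i')-\chi(I_i,L_i)=-\nd L_i-\chi(I_i,L_i).
\end{align*}
So \eqref{eq:total} equals $n^2\lambda$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The upper bound}
We return to the setting of \S\ref{ss:reps}, and write $\alpha=(\alpha_1,\alpha_2)$, $\beta=(\beta_1,\beta_2)$. The function
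\[
 s=-\sum_{\nu,k,l}\tr\bigl(\xi^\nu_{kl}\beta_\nu u^kv^l\alpha_\nu\bigr)
\]
on $\fM_0$ is $\C^\times$-invariant. On the fixed locus it is a general linear form in the coordinates.
Let $\phi_s=(R\Gamma_{\re s\ge0}\,\cdot\,)|_{s=0}$ be the vanishing cycle functor, which is exact for the perverse $t$-structure.
It commutes with hyperbolic restriction \cite{Ric,Des}. So, with $\fE=p^{-1}(0)$,
\begin{equation}\label{eq:commute}
 H^*_{\{0\}}(\Res\IC_\kk)=H^*_\fE(\IC_\kk),\qquad H^*_{\{0\}}(\phi_s\Res\IC_\kk)=H^*_\fE(\phi_s\IC_\kk).
\end{equation}

Let $\cA(\bd)$ be the smooth variety of isomorphism classes of all tuples $(u,v,w,\alpha,\beta)$ such that $\alpha(W)$ generates $V$ under $u,v$.
On it consider
\[
 \Psi=\tr\bigl(w([u,v]+\alpha\beta)\bigr)+s .
\]
The variable $w$ is a Lagrange multiplier, so the critical scheme of $\Psi$ is isomorphic to that of $s\varpi$ on $\fM(\bd)$.

The next statement is the counterpart for quiver varieties of the bound in \cite[Theorem 2.1]{Dro}.

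\begin{proposition}\label{prop:upper}
We have $\mu_j(\kk)=0$ for all $\kk$ and all $j>h$.
\end{proposition}

\begin{proof}
Take a critical point of $\Psi$ lying over $\fE$. Then $\beta_1=0$, and $\beta_2$ kills the subspace $V_2$ generated by $\alpha_2(W_2)$ under $u,v$.
The critical equations in $\alpha,\beta$ are
\[
 w\alpha_\nu=\sum u^kv^l\alpha_\nu\xi^\nu_{kl},\qquad\beta_\nu w=\sum\xi^\nu_{kl}\beta_\nu u^kv^l .
\]
The remaining ones express the commutators of $u,v,w$ as sums of words passing through $W_2$. So these commutators kill $V_2$ and take values in $V_2$.
Hence $V_2$ is $w$-stable and $V/V_2$ is a module. By \eqref{eq:framing} we get maps $\bar X\to V/V_2\to Y$, and their composite determines our point of $\fE$.

Thus the support of the perverse sheaf $\phi_s\IC_\kk$ meets $\fE$ in dimension at most $h$. Therefore $H^{-j}_\fE(\phi_s\IC_\kk)=0$ for $j>h$.
By \eqref{eq:commute}, $\Res\IC_\kk$ has no summand $\C_0[j]$ with $j>h$.
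\end{proof}

\subsection{The bound is attained}
Let $\bd=\underline{\dim}\,I$. Let $\cA'\subset\cA(\bd)$ be given by $\alpha_2=0$, $\beta_1=0$, and let $x\in\cA'$ be the point
defined by $\bar X\twoheadrightarrow I\hookrightarrow Y$. Near $x$,
\[
 \Psi=\Phi+\sum_kz_kg_k,
\]
where the $z_k$ are the entries of $\beta_1,\alpha_2$, and the functions $g_k$ on $\cA'$ are the equations \eqref{eq:framing}.
Let $n$, $\tilde I$ and the null variety $\cL$ be as in Theorem~\ref{thm:null}.

\begin{lemma}\label{lem:morse}
We have $\ind\cL=\delta(\tilde I)$, and $\tilde I$ and $I^n$ are smooth points of the same component of $\Rep_{n\bd}$.
There are local coordinates at $x$ which include the $z_k$ and the $g_k$, and in which $\Phi$ is a quadratic form in the other coordinates.
The critical locus of $\Psi$ is smooth of dimension $h$ at $x$.
\end{lemma}

\begin{proof}
The equations $d\Phi=0$ and $g_k=0$ on $\cA'$ define the scheme of diagrams $\bar X\to V\to Y$. At $x$ the first map is surjective and the second is
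injective. So composition embeds the tangent space at $x$ in $\cH$. Counting unknowns and equations gives
\[
 \delta(I)+\chi(I,\sP)+\chi(I,\sY)\le h,
\]
that is, $\delta(I)\le\lambda$. In case of equality, that tangent space has dimension $h$ and the $dg_k$ are independent on the kernel of the Hessian of $\Phi$.
By \eqref{eq:index} and semicontinuity,
\[
 n^2\lambda=\ind\cL\le\delta(\tilde I)\le n^2\delta(I)\le n^2\lambda .
\]
So equality holds throughout. Hence $\Rep_{n\bd}$ is smooth at $\tilde I$, and also at its specialization $I^n$, where the tangent dimension is the same.
Taking fixed points of a torus, we see that $\Rep_{\bd}$ is smooth at $I$. The Morse--Bott lemma for $\Phi$ now gives the coordinates.
\end{proof}

For a holomorphic function $\Theta$ on a manifold $\mathcal B$, put $\mathcal B^+=\{\re\Theta\ge0\}$. For $b\in\Theta^{-1}(0)$, the local homology
$\Lambda_b=H_*(\mathcal B^+,\mathcal B^+\setminus\{b\})$ is, up to a shift, the stalk of $\phi_\Theta\C$ at $b$. Along the smooth locus of the critical scheme,
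these groups form a local system of rank one. We say that a closed subvariety $\cZ\subset\Theta^{-1}(0)$ \emph{detects} $b$ if the map
$H^{BM}_*(\cZ)\to\Lambda_b$ is nonzero. We shall use three times that a bundle of closed half-spaces has no Borel--Moore homology.

\begin{proposition}\label{prop:lower}
We have $\mu_h(\m*\n)\ne0$.
\end{proposition}

\begin{proof}
Let $\cZ\subset\cA'$ be the locus $[u,v]=0$. We first show that $\cZ$ detects $x$ for the function $\Phi$ on $\cA'$.

In the coordinates described after \eqref{eq:index}, the complement of $\cL$ in $\{\re\Phi\ge0\}$ is a bundle of half-spaces.
So $[\cL]$ has nonzero image in $\Lambda_{\tilde I}$. By Lemma~\ref{lem:morse} and local constancy, it has nonzero image in $\Lambda_{I^n}$.
Define $\cZ_n\subset\cA'_n$ like $\cZ\subset\cA'$, with $V,W_1,W_2$ replaced by their $n$-th powers. By smooth pullback and descent, $\cL$ gives a
subvariety $\cL_n\subset\cA'_n$ whose class is nonzero in $\Lambda_{x^n}$.

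The torus $T=(S^1)^n$ acts on $\cA_n'$ through $W^n$. It preserves $\Phi$ and $\cL_n$, and $(\cA')^n$ is open and closed in its fixed locus.
The complement of $\cZ_n$ in $(\cA_n')^+$ is a bundle of half-spaces in the variable $w$. So the equivariant class of $\cL_n$ in $(\cA'_n)^+$ comes from $\cZ_n$.
Its image generates the equivariant version of $\Lambda_{x^n}$, which is free of rank one over $H_T^*(\mathrm{pt})$.
By the localization theorem, a nonzero multiple of the class comes from $\cZ_n^T$. Hence the map from
$H^{BM}_*(\cZ)^{\otimes n}\otimes H^*_T(\mathrm{pt})$ to that free module is nonzero. It factors through the local homology of $((\cA')^+)^n$ at $x^n$,
which is $\Lambda_x^{\otimes n}\otimes H_T^*(\mathrm{pt})$. So $\cZ$ detects $x$.

In the coordinates of Lemma~\ref{lem:morse}, the complement of $(\cA')^+$ in $\cA(\bd)^+$ is again a bundle of half-spaces. So $\cZ$ also detects $x$ for $\Psi$ on $\cA(\bd)$.
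A fortiori, it detects $x$ on the intermediate manifold $\{[u,v]+\alpha\beta=0\}$. This manifold is a vector bundle over $\fM(\bd)$, on which $\Psi$ is the pullback of $s\varpi$.
Moreover, $\cZ$ is the preimage of a closed subvariety of $\varpi^{-1}(\fE)$. Therefore $\varpi^{-1}(\fE)$ detects the image of $x$ in $\fM(\bd)$.

Let $\bar x$ be the image of $x$ in $\fM_0$. As $I\to Y$ is injective, \eqref{eq:star} shows that $\bar x$ lies in the stratum $\kk=\m*\n$.
Near $\bar x$ we have $\varpi_*\C[\dim\fM(\bd)]=\IC_\kk$. So the composite
\[
 H^*_\fE(\IC_\kk)\to H^*_\fE(\phi_s\IC_\kk)\to H^*(\phi_s\IC_\kk)_{\bar x}
\]
is nonzero. By Lemma~\ref{lem:morse} its target is concentrated in degree $-h$. By \eqref{eq:commute}, $\Res\IC_\kk$ therefore has a summand $\mathcal G[j]$,
with $\mathcal G$ simple and perverse, such that
\[
 H^{j-h}_{\{0\}}(\mathcal G)\to H^{j-h}_{\{0\}}(\phi_s\mathcal G)
\]
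is nonzero. Since $s$ is a general linear form, near the origin $\phi_s\mathcal G$ is a perverse sheaf supported at the origin. Hence $j=h$.
Then $\Hom(\C_0,\mathcal G)=H^0_{\{0\}}(\mathcal G)\ne0$, so $\mathcal G=\C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:upper} and~\ref{prop:lower}, Theorem~\ref{thm:input} applies with $\kk=\m*\n$ and $j=h$.
So $Z(\m*\n)$ embeds in $Z(\m)\times Z(\n)$. The multisegments $\m$ and $\n$ were arbitrary.
\end{proof}

\end{document}
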